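\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}\newcommand{\F}{\mathbf F}\newcommand{\Gm}{\mathbf G_m}
\newcommand{\Qbar}{\overline{\mathbf Q}_p}\newcommand{\OO}{\mathscr O}
\newcommand{\EE}{\mathscr E}\newcommand{\WW}{\mathcal W}\newcommand{\pp}{\mathfrak p}
\newcommand{\htimes}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\val}{val}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\slp}{sl}
\DeclareMathOperator{\ad}{ad}

\begin{document}

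\title{The spectral halo for Hilbert modular forms at an arbitrary odd prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a halo theorem for the eigenvariety of a totally definite quaternion algebra split at an odd prime $p$, with no condition on the decomposition of $p$ in the totally real field or on the residual representation. Near suitable characteristic $p$ weights, including the parallel ones, the eigenvariety is a disjoint union of pieces which are finite over weight space, and on each piece the slopes are exactly proportional to the valuation of the weight. We deduce that, for highly ramified nebentypus, the slopes in every weight are generated by the slopes in parallel weight $2$, as predicted by Birkbeck. The proof is Galois-theoretic and uses $(\varphi,\Gamma)$-modules over pseudorigid spaces.
\end{abstract}

\maketitle

\section{Introduction}

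The halo conjecture of Coleman--Mazur and Buzzard--Kilford \cite{CM,BK} describes the eigencurve near the boundary of weight space. It asserts that the curve breaks up into pieces which are finite over weight space, that the slope on each piece is proportional to the valuation of the weight, and that the constants of proportionality form finitely many arithmetic progressions. It was proved by Liu--Wan--Xiao \cite{LWX} for definite quaternion algebras over $\Q$, and by Diao--Yao \cite{DY} for $\mathrm{GL}_2/\Q$.

Less is known over a totally real field $F$. When $p$ splits completely, Ren--Zhao \cite{RZ}, following Johansson--Newton \cite{JN2}, obtained a decomposition into finite pieces and confined the slopes to explicit intervals; they left exact proportionality as a conjecture. For non-split $p$, Birkbeck made a conjecture on the basis of computations \cite{Bir1} and studied the case of $\Q(\sqrt5)$ at $p=2$ \cite{Bir2}. The method of \cite{LWX} needs a lower bound for the Newton polygon of $U_p$ which is attained at many points, and the natural bounds are not attained in general; see \cite[\S1.1]{RZ}, and \cite{Ye} for unitary groups.

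Eigenvarieties extend over characteristic $p$ points at the boundary of weight space \cite{AIP,JN1}. Bellovin \cite{Bel1,Bel2} developed a theory of $(\varphi,\Gamma)$-modules over such spaces, and used it to show that Galois representations at boundary points are trianguline. In this paper we use her theory to prove a halo theorem for every $F$ and every odd $p$.

Let $F$ have degree $g$, let $S_p$ be its set of places above $p$, and let $B/F$ be a totally definite quaternion algebra split at $S_p$. Let $\EE\to\WW$ be its extended eigenvariety, and let $\lambda_\pp$ be the $U_\pp$-eigenvalue. We fix the central character of the weight, so that $\WW$ parametrizes characters of $\OO_p^\times=\prod_{\pp}\OO_\pp^\times$ and has coordinates $T_1,\dots,T_g$ on each component (see \S\ref{sec:setup}). If $L$ is a local field of characteristic $p$, we say that a weight $\nu_0\colon\OO_p^\times\to L^\times$ is \emph{admissible} if each $\nu_0(\OO_\pp^\times)$ is a $p$-adic Lie group of dimension $1$. Parallel boundary weights are admissible. So is every limit of finite order characters whose conductors grow at the same rate at all $\pp$.

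\begin{thm}\label{thm:halo}
Let $\nu_0$ be admissible, and number the coordinates so that $T_1(\nu_0)\neq0$. There are an open neighborhood $\mathcal V\subset\WW$ of $\nu_0$, an integer $N\geq1$, and a decomposition
\[ \EE|_{\mathcal V}=\coprod_{a\in(\frac1N\Z_{\geq0})^{S_p}}\EE_a \]
into open and closed subspaces which are finite over $\mathcal V$, such that $|\lambda_\pp|=|T_1|^{a_\pp}$ at every rank-$1$ point of $\EE_a$. The multiplicity with which $a$ occurs is the same at all weights in $\mathcal V$.
\end{thm}

This has consequences for classical forms. For a finite order character $\chi$ of $\OO_p^\times$, let $p^{m_\pp}$ be its order on the torsion-free part of $\OO_\pp^\times$, and let $m(\chi)=\max_\pp m_\pp$. We say that $\chi$ is \emph{$c$-balanced} if $m_\pp\geq m(\chi)-c$ for all $\pp$. This is no condition when there is only one prime above $p$. For $k\in\Z_{\geq2}^g$, let $\mathcal S_k(\chi)$ and $\mathcal S_k^\dagger(\chi)$ be the multisets of finite $U_p$-slopes of classical and overconvergent forms of weight $k$ and character $\chi$. These, and the Teichm\"uller characters $\omega^n$, are normalized in \S\ref{sec:classical}.

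\begin{thm}\label{thm:slopes}
For every $c$ there are $m_0$ and $N$ such that the following holds. If $\chi$ is $c$-balanced and $m(\chi)\geq m_0$, then for every $k$
\[ \mathcal S_k^\dagger(\chi)=\coprod_{n\in\Z_{\geq0}^g}\bigl(\mathcal S_2(\chi\omega^{-n})+|n|\bigr),\qquad
\mathcal S_k(\chi)=\coprod_{0\leq n\leq k-2}\bigl(\mathcal S_2(\chi\omega^{-n})+|n|\bigr), \]
where $|n|=\sum n_\tau$. All of these slopes lie in $(Np^{m(\chi)})^{-1}\Z$.
\end{thm}

This is the recipe predicted in \cite[Conjecture 1]{Bir1}. Both theorems rest on the following bound, which is uniform in the slope.

\begin{thm}\label{thm:degree}
Let $\nu_0$ be admissible. There are a neighborhood $\mathcal V$ of $\nu_0$ and a constant $C$ such that, for every $x\in\EE(\Qbar)$ over $\mathcal V$, the residue field of $x$ has degree at most $C$ over the residue field of its weight.
\end{thm}

We do not estimate any Newton polygon. Instead, we show that near the boundary the $\Gamma$-cohomology of a rank-$1$ $(\varphi,\Gamma)$-module for a $p$-adic field $K$ is concentrated on $[K:\Q_p]$ small $\Gamma$-stable unions of discs. A trianguline module of rank $2$ splits canonically away from these, and on each of them it is described by one scalar. This is analogous to the turning points and Stokes multipliers of a differential equation. The splitting is bounded independently of the slope, so the Galois conjugates of any eigenform arise by regluing inside a single quasi-compact family. They are isolated in this family by a theorem of Newton--Thorne \cite{NT}, and a theorem of Lipshitz--Robinson \cite{LR} then bounds their number. This proves Theorem~\ref{thm:degree}. We deduce Theorem~\ref{thm:halo} by a maximum principle, and Theorem~\ref{thm:slopes} by comparing nearby locally algebraic weights, in the spirit of \cite{BP,LWX}.

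The appendix contains two lemmas on the Galois representations carried by $\EE$.

\begin{remark}
Our constants are not effective, and we assume $p\neq2$ throughout. Our results are local on the boundary. We do not prove Birkbeck's further prediction that the rescaled slopes depend only on the component of weight space, and we do not treat unbalanced conductors, which the conjecture in \cite[\S1.3]{RZ} includes.
\end{remark}

\section{Background}

\subsection{Pseudorigid spaces}
Let $E/\Q_p$ be a sufficiently large finite extension, with ring of integers $\OO$, uniformizer $\varpi$, and residue field $\F$. For $n\geq1$ put
\[ A_{n,0}=\OO[\![u]\!]\Bigl\langle\frac{\varpi}{u^n},\frac{y_2}{u^n},\dots,\frac{y_g}{u^n}\Bigr\rangle,\qquad A_n=A_{n,0}[1/u],\qquad U_n=\Spa A_n. \]
The $U_n$ are shrinking neighborhoods of the point $o=\{\varpi=y_i=0\}$, whose residue field is $L=\F(\!(u)\!)$. We write $U$ for one of them, and \emph{shrinking $U$} means increasing $n$. A \emph{pseudoaffinoid} will be an affinoid of topologically finite type over some $U_n$.

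A \emph{point} of a pseudoaffinoid $\Omega$ is a continuous homomorphism from $\OO(\Omega)$ to a complete field with a rank-$1$ valuation. We always normalize this valuation by $v(u)=1$ and put $|\cdot|=p^{-v}$. In particular, $|p|$ is small on $U_n$ for large $n$. The equivalence classes of points form a compact metrizable space $\mathcal M(\Omega)$. A bound is \emph{uniform} if it does not depend on the point.

To \emph{enlarge $L$} to a finite extension $\F'(\!(u')\!)$, we enlarge $E$, lift the power series $u(u')$ by Teichm\"uller representatives, and pull everything back. This is a finite flat base change, and it multiplies $v$ by an integer.

\begin{lemma}\label{lem:perturb}
Let $\Theta$ be a continuous endomorphism of an orthonormalizable $A_{n_0}$-module $H$. Suppose that its fiber at $o$ is injective, with cokernel of finite dimension $h$. Then over $U_n$, for large $n$, there is a map $\iota$ such that $(\Theta,\iota)\colon H\oplus A_n^h\to H$ is an isomorphism.
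\end{lemma}
\begin{proof}
Choose $\iota$ at $o$. Lift the matrices of $\iota$ and of $(\Theta,\iota)^{-1}$ to bounded matrices over $\OO[\![u]\!][1/u]$. Any $a\in A_{n_0,0}$ is congruent modulo $u^{n-n_0}A_{n,0}$ to any lift of $a(o)$ in $\OO[\![u]\!]$. Hence, for large $n$, the second matrix is an approximate two-sided inverse of $(\Theta,\iota)$.
\end{proof}

\subsection{$(\varphi,\Gamma)$-modules}\label{sec:phigamma}
Let $K/\Q_p$ be finite. We will be free to enlarge $K$, so we assume that $\mu_p\subset K$ and that $K(\mu_{p^\infty})/K$ is totally ramified. Then $\Gamma=\Gamma_K\cong\Z_p$, and we fix a generator $\gamma$. Write $z=\pi_K$ and $\pi=\pi_{\Q_p}$ for the usual coordinates.

For small $s$, Bellovin's rings $\Lambda_{A,I,K}$ \cite[\S2.1]{Bel2} are the rings of functions on spaces $X^{[r,s]}$ over $\Spa A$. Each $X^{[r,s]}$ is a disjoint union of copies of the annulus $r\leq v(z)\leq s$, one for each embedding of the residue field of $K$ into $\F$. The group $\Gamma$ preserves the components. The map $\varphi\colon\OO(X^{[r,s]})\to\OO(X^{[r/p,s/p]})$ permutes them cyclically, satisfies $\varphi(z)=z^p$ in characteristic $p$, and has a left inverse $\psi$.

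By \cite[Theorem 1.1]{Bel1}, a family $V$ of representations of $\Gal_K$ over a pseudoaffinoid has an associated $(\varphi,\Gamma)$-module $D(V)$, which becomes isomorphic to $V$ over the perfect period ring. The functor $D$ is exact and commutes with base change. If $V$ has a free lattice, then $D(V)$ is free after enlarging $K$.

For a unit $\alpha$, let $D_\alpha$ be the trivial $\Gamma$-module with $\varphi$ multiplied by $\alpha$ on the first component. Every module of character type has the form $D(\kappa)\otimes D_\alpha$ for a Galois character $\kappa$.

We use the following facts from \cite[\S3]{Bel2}, where $r\leq s/p$.
\begin{enumerate}
\item Restriction is an equivalence between $\varphi$-modules on $X^{(0,s]}$ and on $X^{[r,s]}$.
\item Given $D$, if $s$ is small then $\gamma-1$ is invertible on $D(X^{(0,s]})^{\psi=0}$.
\item Given $D$, if $s$ is small then $H^\bullet_{\varphi,\Gamma}(D)$ is computed by $\gamma-1$ acting on the complex $\varphi-1\colon D(X^{[r,s]})\to D(X^{[r,s/p]})$.
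\end{enumerate}
A morphism of $\varphi$-modules on $X^{(0,s]}$ which is only defined near the boundary extends to $X^{(0,s]}$, by applying $\psi$ repeatedly.

\subsection{Subanalytic sets}
We say that a subset of $\C_p^m$ is \emph{definable} if it is first-order definable in the valued field $\C_p$ equipped with the separated power series of \cite{Lip}. These series include the elements of $\OO\langle\xi_1,\dots,\xi_m\rangle[\![u]\!]$, viewed as functions on $\{|\xi_i|\leq1,\ |u|<1\}$. Hence the set of $\C_p$-points of a pseudoaffinoid is definable, and so are the analytic functions on it.

By \cite[Theorem 1.6]{LR}, in a definable family of subsets of $\C_p$, each member is a Boolean combination of a bounded number of discs and points.

\begin{lemma}\label{lem:LR}
In a definable family of subsets of $\C_p^m$, the number of isolated points is bounded.
\end{lemma}
\begin{proof}
The sets of isolated points form a definable family, and they are countable because $\C_p$ is separable. Their coordinate projections therefore contain no disc, so they are finite of bounded size.
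\end{proof}

\section{Turning points in positive characteristic}\label{sec:turning}

Fix a non-zero $T\in L$ with $v(T)>0$, and a continuous homomorphism $\ell\colon\Gal_K\to\Z_p$ which is non-zero on inertia. Put
\[ \kappa=(1+T)^\ell,\qquad M=D(\kappa),\qquad d=[K:\Q_p]. \]
In this section we locate the cohomology of $M$ on the annulus.

\begin{definition}
A \emph{turning point} is an $\overline L$-point of the annulus at which $1+\pi\in(1+T)^{\Q_p}$.
\end{definition}

\subsection{Circles without turning points}
Turning points lie on the circles $v(\pi)\in p^{\Z}v(T)$. Choose a small rational number $r_0>0$ such that there are none with $v(z)=r_0$, and let $Z$ be the set of those with $r_0<v(z)<pr_0$.

The values of $\pi$ on $Z$ form one free orbit of $\Z_p^\times$. Near the boundary, $z\mapsto\pi$ is finite \'etale of degree $[K(\mu_{p^\infty}):\Q_p(\mu_{p^\infty})]$. Hence $Z$ consists of exactly $d$ orbits $Z_1,\dots,Z_d$ of $\Gamma$. We enlarge $L$ so that these points are $L$-rational.

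Choose a rational number $\beta_0>pr_0$, not an integer, so large that discs $v(z-a)\geq\beta_0$ with centers $a$ in different orbits are disjoint. Choose $\gamma'=\gamma^{p^m}$ with $v(\gamma'z-z)>\beta_0+1$ on $X^{[r_0,p^2r_0]}$. By a \emph{test circle} we mean a component of $\{v(z)=r_0\}$ or $\{v(z)=pr_0\}$, or a circle $\{v(z-a)=\beta_0\}$ with $a\in Z$. There are finitely many of them, they are stable under $\gamma'$, and they contain no turning points.

\begin{lemma}\label{lem:below}
If $\mathcal C$ is a test circle, there is some $c_0>0$ such that $|(\gamma'-1)f|\geq c_0|f|$ for all $f\in M(\mathcal C)$.
\end{lemma}
\begin{proof}
We untilt and apply the method of Tate. Choose an embedding $\F\to\C_p^\flat$ compatible with the component containing $\mathcal C$. The condition $(u,\overline\pi_K)\in\mathcal C$ defines a rational subset $\Spa R^\flat$ of the perfectoid torus over $\C_p^\flat$ with coordinate $1+u$, and this subset surjects onto $\mathcal C$. Its untilt $\Spa R$ is a rational subset of the perfectoid torus over $\C_p$ \cite[Theorem 6.3]{Sch}, so it is defined over a finite extension $K'$ of $K$. Thus $R=\C_p\htimes_{K'}R'$ for a Banach $K'$-algebra $R'$, and $\Gal_{K'}$ acts through the first factor. We take $K'$ so large that $\Gal_{K'}$ fixes $\F$ and maps into the closed subgroup generated by $\gamma'$.

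The element $w=\log(1+T)^\sharp$ lies in $R'$. It vanishes only where $1+T\in(1+\pi)^{\Q_p}$, so it is a unit. Put $\kappa^\sharp(\sigma)=\kappa(\sigma)^\sharp$.

Suppose the lemma fails. The comparison isomorphism embeds $M(\mathcal C)$ in $R^\flat(\kappa)$. We obtain $a_i\in R^{\flat\circ}\smallsetminus uR^{\flat\circ}$ with $\kappa(\sigma)\sigma(a_i)-a_i\to0$, uniformly for $\sigma\in\Gal_{K'}$. The map $\sharp$ is multiplicative, equivariant, and uniformly continuous on $R^{\flat\circ}$. Hence the $a_i^\sharp$ are bounded away from $0$, and
\begin{equation}\label{eq:approx}
\kappa^\sharp(\sigma)\sigma(a_i^\sharp)-a_i^\sharp\longrightarrow0\qquad\text{uniformly in }\sigma.
\end{equation}

By \cite[\S3.3]{Tate}, we have $\ell(\sigma)=c\log\chi_{\mathrm{cyc}}(\sigma)+\sigma(b)-b$ for some $c\in K$ and $b\in\C_p$, and $c\neq0$ because $\ell$ is ramified. After enlarging $K'$ and subtracting an element of $K'$ from $b$, we may assume that all of these terms are small. Multiplying $a_i^\sharp$ by $\exp(bw)$, we may then replace $\kappa^\sharp$ in \eqref{eq:approx} by $\eta=\exp(cw\log\chi_{\mathrm{cyc}})$.

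By the Ax--Sen--Tate estimate, applied to coordinates in a Banach basis of $R'$, we may assume that our elements lie in $\widehat K'_\infty\htimes R'$. Tate's normalized traces give decompositions $\widehat K'_\infty=K'_j\oplus W_j$, where a generator $\gamma_j$ of $\Gamma_{K'_j}$ has $(\gamma_j-1)^{-1}$ bounded on $W_j$ independently of $j$. For large $j$, the operator $\eta(\gamma_j)\gamma_j-1$ is therefore invertible on $W_j\htimes R'$. On $K'_j\otimes R'$ it is multiplication by the unit $\eta(\gamma_j)-1$. This contradicts \eqref{eq:approx}.
\end{proof}

\begin{lemma}\label{lem:window}
Let $\{v(w)=b\}$ be a test circle, where $w=z$ or $w=z-a$. There is some $\epsilon>0$ such that $\gamma'-1$ is bijective on the sections of $M$ over $\{b_1\leq v(w)\leq b_2\}$ for all rational $b<b_1\leq b_2<b+\epsilon$.
\end{lemma}
\begin{proof}
Trivialize $M$, and let $\Theta$ be the operator on functions induced by $\gamma'-1$. Let $q$ be a power of $p$. Let $\Theta_0$ be the operator which agrees with $\Theta$ on $1,w,\dots,w^{q-1}$ and is linear over functions of $w^q$. Since we are in characteristic $p$, the norm of $\Theta-\Theta_0$ on all nearby circles is $O(|\gamma'w/w-1|^q)$. Choose $q$ to make this less than $c_0/2$.

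Now $\Theta_0$ is a $q\times q$ matrix of analytic functions of $w^q$. By Lemma~\ref{lem:below}, its determinant is non-zero, and its inverse has operator norm at most $1/c_0$ for the Gauss norm at $b$. For small $\epsilon$, the determinant has no zeros with $b<v(w)<b+\epsilon$. By continuity of Gauss norms, the inverse has norm at most $2/c_0$ in this range. Hence $\Theta$ is invertible on the annuli in question.
\end{proof}

\subsection{Localization of cohomology}
Take $\epsilon$ small enough for all test circles, and for both $M$ and $M^{-1}$. Choose rational numbers
\[ r_0<r^+<r<s/p<s^+/p<r_0+\epsilon/p,\qquad \beta_0<\beta<\beta'<\beta^+<\beta_0+\epsilon, \]
with no integer in $[\beta_0,\beta^+]$, and define the $\Gamma$-stable affinoids
\begin{gather*}
X=X^{[r,s]},\qquad X^\varphi=X^{[r,s/p]},\qquad \Delta_j=\bigcup_{a\in Z_j}\{v(z-a)\geq\beta\},\\
Y=X\smallsetminus\bigcup_{a\in Z}\{v(z-a)>\beta'\},\qquad
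Y^+=X^{[r^+,s^+]}\smallsetminus\bigcup_{a\in Z}\{v(z-a)>\beta^+\}.
\end{gather*}
Only finitely many distinct discs occur here. The space $X$ is covered by $Y$ and the $\Delta_j$, each $Y\cap\Delta_j$ is a union of annuli, and $Y$ lies in the interior of $Y^+$. We enlarge $L$ once more, so that all of the radii become integers.

\begin{prop}\label{prop:local}
The operators $\gamma-1$ and $\gamma'-1$ are bijective on the sections of $M^{\pm1}$ over $Y$, $Y^+$, $X^\varphi$, $Y\cap\Delta_j$, and the union of the boundary circles of $Y^+$. On $M(\Delta_j)$, the operator $\gamma-1$ is injective with $1$-dimensional cokernel.
\end{prop}
\begin{proof}
We have $\gamma'-1=(\gamma-1)^{p^m}$, so Lemma~\ref{lem:window} settles the annuli and the circles. Injectivity in the remaining cases follows by restriction to boundary circles.

Write $h(\cdot)$ for the dimension of the cokernel of $\gamma-1$ on $M(\cdot)$. As $X^\varphi$ contributes nothing to cohomology, $h(X)=\dim H^1_{\varphi,\Gamma}(M)$. This equals $d$ by \cite[\S4.2]{Bel2}, because $\kappa$ has infinite order on inertia. The Mayer--Vietoris sequence gives
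\[ h(Y)+\sum_{j=1}^dh(\Delta_j)=d. \]
The same holds for $Y^+$, and for $M^{-1}$. It therefore suffices to show that $h(\Delta_j)\geq1$ for each $j$.

We deform to characteristic $0$. Lift $T$ to $\widetilde T\in\OO[\![u]\!]$, and lift the centers of the discs. The lifted $\Delta_j$ is $\Gamma$-stable over $U_n$ for large $n$. Consider the family $D((1+\widetilde T)^\ell)$; we may assume that $r_0$ was chosen small enough for fact (2) of \S\ref{sec:phigamma} to apply to it. By Lemma~\ref{lem:perturb}, we may compute $h(\Delta_j)$ at a point where $1+\widetilde T(u)$ is a root of unity $\zeta$ of very large $p$-power order. Call the resulting module $M'$. Its Galois character has finite order.

A point $a\in Z_j$ satisfies $(1+\pi(a))^{p^e}=(1+T)^b$ for some $e\geq0$ and $b\in\Z_p^\times$. At a lift of $a$, the function $1+\pi$ is therefore arbitrarily close to a $p^e$-th root of $\zeta^b$. Since $d\pi/dz$ does not vanish at $a$, Hensel's lemma shows that $\Delta_j$ contains a zero of $t=\log(1+\pi)$.

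Thus $N_i=M'(\varphi^{-i}\Delta_j)/t$ is finite-dimensional and non-zero. We have $N_{i+1}=\varphi(N_i)\oplus N_{i+1}^{\psi=0}$, and $\gamma-1$ is surjective on the second summand by fact (2). Hence the $\Gamma$-coinvariants of $N_i$ do not depend on $i$. For large $i$, the module $N_i$ is a direct factor of the finite-level Sen module of a finite order character, so it has a $\Gamma$-invariant generator. It follows that $N_0$, and hence $M'(\Delta_j)$, has non-zero coinvariants.
\end{proof}

We use the lifted centers to regard all of these affinoids as spaces over $U$. Lemma~\ref{lem:perturb} then gives the following.

\begin{cor}\label{cor:local}
Let $\kappa$ be a character over $U$ whose fiber at $o$ is $(1+T)^\ell$. After shrinking $U$, Proposition~\ref{prop:local} holds over $U$ and at each of its points. The inverses are uniformly bounded, and the cokernel on $\Delta_j$ has a basis defined over $U$.
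\end{cor}

\section{Triangulations}\label{sec:tri}

Let $\kappa_1,\kappa_2$ be characters of $\Gal_K$ over $U$ whose ratio is as in Corollary~\ref{cor:local}. Let $\Omega$ be a pseudoaffinoid over $U$ carrying a rank-$2$ representation $V$ of $\Gal_K$. We assume that $D=D(V)$ and the $D(\kappa_i)$ are free, fix bases, and take $r_0$ small enough for all three. We shrink $U$ when necessary.

We say that $x\in\Omega(\Qbar)$ is \emph{trianguline} if there is an exact sequence
\[ 0\to D(\kappa_1)\otimes D_{\alpha_1}\to D_x\to D(\kappa_2)\otimes D_{\alpha_2}\to0, \]
and we fix one for each such $x$. No bound is imposed on $v(\alpha_1)$. By Corollary~\ref{cor:local}, the sequence has a unique $\Gamma$-equivariant splitting over $Y^+$. By uniqueness, this splitting commutes with $\varphi$ on $X^\varphi$. Let $e_1,e_2\in D_x(Y^+)$ be the images of the bases of $D(\kappa_1)$ and $D(\kappa_2)$.

\subsection{Uniform splittings}
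The vectors $e_i$ are unbounded as $x$ varies. Nevertheless, the lines they span belong to a single quasi-compact family.

\begin{prop}\label{prop:split}
There are a pseudoaffinoid $\Omega'\to\Omega$ and a basis $\mathbf b_1,\mathbf b_2$ of $D$ over $Y_{\Omega'}$, spanning $\gamma'$-stable lines, with the following property. Every trianguline $x$ has a lift $x'\in\Omega'(\Qbar)$ at which $\mathbf b_i$ and $e_i$ span the same line, for $i=1,2$.
\end{prop}
\begin{proof}
Write $\gamma'e_i=c_ie_i$. The units $c_i$ are defined over $U$. Put $\Theta(f)=c_1\gamma'(f)-c_2f$. Below, $C$ denotes various uniform constants.

\emph{Step 1.} Let $\eta$ be the Gauss point of a boundary circle of $Y^+_x$. We claim that
\begin{equation}\label{eq:transverse}
|e_1|_\eta|e_2|_\eta\leq C|e_1\wedge e_2|_\eta.
\end{equation}
By Corollary~\ref{cor:local}, $|f|_\eta\leq C|\Theta f|_\eta$ for every function $f$ on the circle. This extends to meromorphic $f=f_0/Q$. Indeed, $|\gamma'Q/Q-1|_\eta$ is bounded by a uniform constant less than $1$. For a fixed large power $q$ of $p$ and small $U$, the function $Q^q$ is therefore as nearly $\gamma'$-invariant as we wish, and we apply the inequality to $Q^qf$.

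Now write $e_2=e+fe_1$, with $f$ meromorphic and $|e|_\eta|e_1|_\eta=|e_1\wedge e_2|_\eta$. Then $\gamma'e-c_2e=-\Theta(f)e_1$. The matrix of $\gamma'$ on $D$ is uniformly bounded, so $|fe_1|_\eta\leq C|e|_\eta$. This proves \eqref{eq:transverse}.

\emph{Step 2.} Fix a small $\epsilon_1\in|u|^{\Z}$, to be specified in Step 4. Consider a component of $Y^+$, with boundary points $\eta_0,\dots,\eta_m$. It has $m$ holes, with coordinates $w_1,\dots,w_m$ of the form $z$ or $z-a$. The vectors $(v_{\eta_i}(w_j))_i$ do not depend on the point of $U$. Together with $(1,\dots,1)$ they form a basis of $\R^{m+1}$, by the maximum principle on the skeleton.

Choose a power $q$ of $p$, and shrink $U$, so that $\gamma'(w_j^q)/w_j^q$ is sufficiently close to $1$ for all $j$. On each component, divide $e_i$ by a suitable monomial $c\prod_jw_j^{qn_j}$, with $c\in\Qbar^\times$ and $n_j\in\Z$, to make its norm lie between $C^{-1}$ and $C$ at every boundary point. We obtain a matrix $h$ whose columns span the same lines as $e_1$ and $e_2$. By \eqref{eq:transverse} and the maximum principle, $h$ and $h^{-1}$ are uniformly bounded on $Y^+$. In the basis $h$, the matrix of $\gamma'$ is within $\epsilon_1$ of $\diag(c_1,c_2)$.

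\emph{Step 3.} The Mittag-Leffler expansion gives an orthonormal basis of $\OO(Y)$. The coefficients of a function bounded by $C$ on $Y^+$ decay at a uniform geometric rate. To any fixed precision, we can therefore approximate $h$ and $h^{-1}$ on $Y$ by matrices $H$ and $H^*$ which involve a fixed finite set of basis vectors and have uniformly bounded coefficients.

Take these coefficients as coordinates on a polydisc over $\Omega$. Let $\Omega'$ be the locus where $|HH^*-1|\leq|u|$, and where the matrix $(g_{ij})$ of $\gamma'$ in the basis $H$ is within $\epsilon_1$ of $\diag(c_1,c_2)$. Only finitely many of the resulting inequalities on coefficients are non-trivial, so $\Omega'$ is a pseudoaffinoid. The truncations of $h^{\pm1}$ define the lift $x'$.

\emph{Step 4.} In the basis $H$, the vector $(1,f)$ spans a $\gamma'$-stable line if and only if
\[ g_{21}+g_{22}\gamma'(f)=f\bigl(g_{11}+g_{12}\gamma'(f)\bigr). \]
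The operator $f\mapsto c_2\gamma'(f)-c_1f$ has a bounded inverse on $\OO(Y)$ over $U$. If $\epsilon_1$ is small relative to this bound, the contraction principle gives a unique solution with $|f|\leq1$, over $\Omega'$ and at each of its points. This solution is small, and it defines $\mathbf b_1$. We define $\mathbf b_2$ symmetrically. At $x'$ we have $H^{-1}h\equiv1$, so uniqueness identifies our lines with those spanned by the $e_i$.
\end{proof}

We fix the lifts $x'$ from now on.

\subsection{Regluing}
\begin{prop}\label{prop:reglue}
There is a Zariski locally closed subset $\mathcal L$ of a pseudoaffinoid over $\Omega'\times_U\Omega\times\{|t|=1\}$ with the following properties, for every trianguline $x$.
\begin{enumerate}
\item If $(x',y,t)$ is the image of a $\Qbar$-point of $\mathcal L$, there is a non-zero map $D(\kappa_1)\otimes D_{t\alpha_1}\to D_y$.
\item If $\sigma\in\Gal_E$ fixes the image of $x$ in $U$, then $(x',\sigma x,\sigma(\alpha_1)/\alpha_1)$ is the image of a $\Qbar$-point of $\mathcal L$.
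\end{enumerate}
\end{prop}
\begin{proof}
Adjoin to $\Omega'\times_U\Omega$ coordinates $t,t',t_1,\dots,t_d$ of absolute value $1$, and call the resulting ring $A$. Let $D$ and $\widetilde D$ be the modules pulled back from $\Omega'$ and $\Omega$, respectively. Let $\langle t,t'\rangle$ be the automorphism of $D|_Y$ which multiplies $\mathbf b_1$ by $t$ and $\mathbf b_2$ by $t'$. Let $\tau$ be $\langle t,t'\rangle$ on the first component and the identity on the others. Consider $\gamma$-equivariant maps $f_Y\colon D|_Y\to\widetilde D|_Y$ and $f_j\colon D|_{\Delta_j}\to\widetilde D|_{\Delta_j}$ satisfying
\begin{equation}\label{eq:system}
f_j=f_Y\circ\langle t_j,1\rangle\ \text{ on }Y\cap\Delta_j,\qquad
\varphi\circ f_Y=f_Y\circ\tau\circ\varphi\ \text{ on }X^\varphi.
\end{equation}

We first reduce this linear system to a finite one. The equations express the restriction of $f=(f_Y,(f_j))$ to each boundary circle in terms of its restriction to an interior circle. The first equation does this for the circles of radii $\beta$ and $\beta'$. The second expresses $f_Y$ on $v(z)=r$ in terms of $f_Y$ on $v(z)=pr$. After applying $\psi$, it also expresses $f_Y$ on $v(z)=s$ in terms of $f_Y$ on $v(z)=s/p$. Restriction to an interior circle is compact, and a function is recovered from its boundary values by a bounded operator. Hence there is a compact $A$-linear operator $\mathcal K$ such that every solution, at every point, satisfies $f=\mathcal Kf$.

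Write $\mathcal K=\mathcal K_0+\mathcal K_1$, where $\|\mathcal K_1\|<1$ and the image of $\mathcal K_0$ lies in the span of finitely many basis vectors. Then $f=(1-\mathcal K_1)^{-1}\mathcal K_0f$. Thus every solution has the form $\sum_{i=1}^m\xi_if^{(i)}$, for fixed $f^{(i)}$ defined over $A$. Let $\mathcal L\subset\Spa A\langle\xi_1,\dots,\xi_m\rangle$ be the locus where this sum is a $\gamma$-equivariant solution with $f_Y(\mathbf b_1)\neq0$. It is Zariski locally closed, since the ring is noetherian.

For (1), the sections $f_Y(e_1)$ and $t_j^{-1}f_j(e_1)$ glue to a non-zero section over $X$. By \eqref{eq:system}, it defines the required map over $X$, and hence over the Robba ring.

For (2), let $f_Y$ send $e_i$ to $\sigma(e_i)$, and put $t=\sigma(\alpha_1)/\alpha_1$ and $t'=\sigma(\alpha_2)/\alpha_2$. The second equation then holds. Over $\Delta_j$, the class of $D_x$ as an extension of $\Gamma$-modules is a scalar $a_j$ times a basis vector fixed by $\sigma$, by Corollary~\ref{cor:local}. The class of $D_{\sigma x}$ is $\sigma(a_j)$ times the same vector. Put $t_j=\sigma(a_j)/a_j$, or $t_j=1$ if $a_j=0$. There is an equivariant isomorphism $f_j$ inducing $(t_j,1)$ on the graded pieces. The first equation holds because the splittings over $Y\cap\Delta_j$ are unique. Finally, $t$, $t'$ and the $t_j$ have absolute value $1$, and we may scale $f$ so that $|\xi_i|\leq1$.
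\end{proof}

\subsection{Slopes modulo $\Z$}
Let $\Sigma'\subset\mathcal M(\Omega')$ be the closure of the set of lifts $x'$.

\begin{prop}\label{prop:sl}
There is a continuous function $\slp\colon\Sigma'\to\R/\Z$ with $\slp(x')=v(\alpha_1)$. If $\xi\in\Sigma'$ has characteristic $p$, then $\slp$ takes only countably many values on the set of $\xi'\in\Sigma'$ such that $V_\xi$ and $V_{\xi'}$ have the same semisimplification over a common extension of their residue fields over $U$.
\end{prop}
\begin{proof}
Let $N$ be a free rank-$1$ module on $Y$, over some point, with a Frobenius structure on $X^\varphi$. If $\mathbf b$ is a basis, let $\slp(N)$ be the sum of the valuations of $\varphi(\mathbf b)/\mathbf b$ at the Gauss points $v(z)=r$ of the components. The valuations of a unit on a component of $Y$ at $v(z)=r$ and $v(z)=pr$ differ by an integer, because the centers are lifted from $L$ and the radii are integers. Hence $\slp(N)\in\R/\Z$ does not depend on $\mathbf b$. We have $\slp(D(\kappa_1))=0$ at $o$, and therefore on all of $U$ after shrinking. So $\slp(D(\kappa_1)\otimes D_\alpha)=v(\alpha)$.

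The line $N_1$ spanned by $\mathbf b_1$ is $\varphi$-stable at each $x'$, and hence at each point of $\Sigma'$. The function $\slp(N_1)$ is continuous and has the required values.

For the second claim, work over an algebraically closed complete common extension. There $V_\xi$ and $V_{\xi'}$ are either isomorphic, or triangular with the same diagonal characters up to order. The matrices expressing this are defined over a pseudoaffinoid algebra mapping to the field: adjoin their entries, scaled by a power of $u$, to $\OO(\Omega'\times_U\Omega')$, and divide by the kernel. We may therefore apply the functor $D$. The resulting isomorphisms and filtrations are defined over $\varphi^{-i}Y$ for large $i$.

In characteristic $p$, no point of the annulus has a finite $\gamma'$-orbit, because $1+\pi$ is not a $p$-power root of unity. A non-zero map of rank-$1$ modules on $\varphi^{-i}Y$ which commutes with $\varphi$ and $\gamma'$ therefore has no zeros, and is an isomorphism. By the Jordan--H\"older argument, the pullback of $N_{1,\xi'}$ to $\varphi^{-i}Y$ is isomorphic to that of $N_{1,\xi}$ or of $D_\xi/N_{1,\xi}$. On $\varphi^{-i}Y$, the recipe above defines an invariant in $\R/\Q$ which is compatible with pullback. Hence $\slp(\xi')$ lies in one of two cosets of $\Q/\Z$.
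\end{proof}

\section{Applications to eigenvarieties}

\subsection{Set-up}\label{sec:setup}
Write $\OO_\pp^\times=\mu_\pp\times P_\pp$, with $\mu_\pp$ finite and $P_\pp$ torsion-free. Put $\mu=\prod\mu_\pp$ and $P=\prod P_\pp$. Let $\WW$ be the disjoint union, over the characters of $\mu$, of the analytic loci of $\Spa\OO[\![P]\!]=\Spa\OO[\![T_1,\dots,T_g]\!]$.

Fix a finite order character $\vartheta$ of $\OO_p^\times$, and attach to $\nu\in\WW$ the weight $\diag(a,d)\mapsto\nu(a/d)\vartheta(d)$. As $p$ is odd, every overconvergent eigenform has a twist with the same slopes whose weight is of this form, for some $\vartheta$. Fix a sufficiently small tame level, and a finite set $S\supset S_p$ containing the bad places.

Let $\EE\to\WW$ be the reduced extended eigenvariety of $B^\times$ \cite{JN1}, for the Hecke operators outside $S$ and the integrally normalized $U_\pp$. Its characteristic $0$ locus $\EE^{\mathrm{rig}}$ is the eigenvariety of \cite{Buz}. We use the following standard facts.
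\begin{enumerate}
\item The map $\EE\to\WW$ is locally finite and torsion-free, and $\EE\to\WW\times\Gm^{S_p}$ is finite. The ordinary locus is open and closed, and finite over $\WW$. Every irreducible component of $\EE^{\mathrm{rig}}$ contains classical points with fixed slopes and with all weights arbitrarily large \cite{Buz,Che1}.
\item Each $x\in\EE(\Qbar)$ has a semisimple representation $\rho_x\colon\Gal_{F,S}\to\mathrm{GL}_2(\Qbar)$, whose traces are analytic functions of $x$. Only finitely many determinants occur, and we assume they are defined over $E$.
\item There are characters $\delta_{1,\pp},\delta_{2,\pp}$ of $F_\pp^\times$ over $\EE$ with $\delta_{1,\pp}(\varpi_\pp)=\lambda_\pp$. Their restrictions to $\OO_\pp^\times$ come from $\WW$, and the ratio of these restrictions is $\nu^{\pm2}$ times a fixed character, the sign depending on conventions. They give the determinant and the Sen weights of $\rho_x|_{\Gal_{F_\pp}}$. The rank-$1$ module attached to $\delta_{1,\pp}$ maps non-trivially to $D(\rho_x|_{\Gal_{F_\pp}})$ \cite[\S6.3]{KPX}.
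\end{enumerate}
We say that $x$ is \emph{non-integral} if, at every embedding, its two Sen weights do not differ by an integer. In that case the image of the map in (3) is saturated, so it gives a triangulation with parameters $(\delta_{1,\pp},\delta_{2,\pp})$.

Now fix an admissible $\nu_0$ with values in $L$ and with $T_1(\nu_0)\neq0$. Lift $T_i(\nu_0)$ to $\widetilde T_i\in\OO[\![u]\!]$ by Teichm\"uller representatives. Define $U\to\WW$ by
\[ T_1=\widetilde T_1(u),\qquad T_i=\widetilde T_i(u)+y_i\quad(i\geq2). \]
This is the restriction of a finite flat map to a rational subset. It therefore has bounded degree, and its image is an open neighborhood of $\nu_0$. The function $v(T_1)$ is a constant integer on $U$. It suffices to prove Theorems~\ref{thm:halo} and~\ref{thm:degree} for the pullback $\EE_U$.

By Lemma~\ref{lem:compact}, there is a pseudoaffinoid $\Omega$ over $U$ carrying a representation $V$ of $\Gal_{F,S}$ which specializes to every $\rho_x$. We fix a lift to $\Omega$ of each $x\in\EE_U(\Qbar)$, and denote it by $x$ as well.

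Extend $\delta_{i,\pp}|_{\OO_\pp^\times}$ to Galois characters $\kappa_{i,\pp}$ by sending $\varpi_\pp$ to $1$. Since $\nu_0$ is admissible, their ratio at $o$ has the form $(1+T)^\ell$ over a sufficiently large finite extension $K_\pp/F_\pp$. So \S\ref{sec:tri} applies at each $\pp$. Non-integral points are trianguline, and $\alpha_{1,\pp}$ is a fixed positive power of $\lambda_\pp$.

\subsection{Fields of definition}
\begin{proof}[Proof of Theorem~\ref{thm:degree}]
The ordinary locus is finite over $U$, so we may ignore it. Let $x$ lie over a point of $U$ defined over a finite extension $E'/E$. Suppose first that $x$ is non-integral and lies in the open set of Lemma~\ref{lem:isolated}.

Choose $\sigma_1,\dots,\sigma_m\in\Gal_{F,S}$ to be the words of length at most $3$ in topological generators of the image of $V$ and their inverses. Every trace is a limit of polynomials over $\Z_p$ in the traces of the $\sigma_i$.

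For $x'=(x'_\pp)$ in the fiber product of the $\Omega'_\pp$ over $\Omega$, let $\mathcal R(x')$ be the set of tuples
\[ \bigl((\tr V_y(\sigma_i))_i,\ (t_\pp)_\pp\bigr) \]
such that $\det V_y=\det V_{x'}$ and each $(x'_\pp,y,t_\pp)$ is the image of a $\C_p$-point of $\mathcal L_\pp$. This is a definable family. By Lemma~\ref{lem:LR}, its members have a bounded number of isolated points.

Let $x'$ be the lift of $x$. By Proposition~\ref{prop:reglue}(2), each conjugate $\sigma x$ of $x$ over $E'$ gives a point of $\mathcal R(x')$. This point is isolated. Indeed, $\Qbar$-points are dense in the $\C_p$-points of a rigid space over a finite extension of $\Q_p$. If the point were not isolated, Proposition~\ref{prop:reglue}(1) would therefore produce a sequence of the kind excluded by Lemma~\ref{lem:isolated} at $\sigma x$. The point determines $\rho_{\sigma x}$ and a fixed power of each $\lambda_\pp(\sigma x)$. Hence $x$ has at most $C$ conjugates, for a constant $C$ independent of $x$.

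For general $x$, choose a neighborhood which is finite and surjective over a ball in $U_{E'}$, and which has no other point over the weight of $x$. The points excluded above map into countably many nowhere dense analytic subsets of the ball. By Baire's theorem, some sequence of $E'$-points avoids these subsets and converges to the weight of $x$. Thus $x$ is a limit of points of degree at most $C$ over $E'$. Since $E'$ has only finitely many extensions of degree at most $C$, the point $x$ is defined over one of them.
\end{proof}

We put $N=C!$.

\subsection{The halo}
Let $U=U_{n_0}$. The \emph{depth} of a point of $U$ is $\min(v(\varpi),v(y_2),\dots,v(y_g))$. We consider two kinds of \emph{base curves} in $U$, each equipped with a function $\theta$:
\begin{itemize}
\item the annulus $\{y=0\}$, with coordinate $u$ and $\theta=v(\varpi)>n_0$;
\item the discs $\{u=u_0,\ y=wb\}$, with coordinate $w$ and $\theta=v(w)>n_0$. Here $u_0\in\Qbar$, and $b\in\Qbar^{g-1}$ has norm $1$.
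\end{itemize}
Every $\Qbar$-point of depth greater than $n$ is joined to the annulus by a disc, within the locus of depth greater than $n$.

By a \emph{curve} we mean the normalization $\mathcal C$ of the reduced pullback of $\EE$ to a base curve, viewed as a Berkovich space over $\C_p$. It is smooth and has no boundary. We use the slope formula \cite[Theorem 5.15]{BPR}. It says that for a non-zero function $f$ on $\mathcal C$, the function $\log|f|$ is piecewise affine, is locally constant off a locally finite graph, and has outgoing slopes summing to zero away from the zeros of $f$.

Let $\mathcal T\subset\OO(\Omega)$ be the ring generated by $\OO(U)$ and the traces. Its elements define functions on every curve. For $e\in\Z^{S_p}$, put $\lambda^e=\prod\lambda_\pp^{e_\pp}$.

\begin{lemma}\label{lem:edge}
Let $f\in\mathcal T$. Along an edge of a curve on which $\theta$ is non-constant and $f\neq0$, the function $v(\lambda^ef)$ is piecewise affine in $\theta$, with slopes in $\frac1N\Z$.
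\end{lemma}
\begin{proof}
Let $w$ be the coordinate on the base curve, and let $E'$ be its field of definition, so that $E'=E$ for the annulus. Normalize $\val$ by $\val(E'^\times)=\Z$. Take an annulus in $\mathcal C$ around part of the edge, on which $w$ and $f$ are units. There $\val(\lambda^ef)=a+b\val(w)$ for constants $a$ and $b$.

Let $l$ be a large prime, and let $j/l$ lie in the range of $\val(w)$. The point $w=\varpi_{E'}^{j/l}$ lifts to this annulus, so Theorem~\ref{thm:degree} gives $al+bj\in\frac1N\Z$. Varying $j$ and then $l$, we see that $a,b\in\frac1N\Z$. Dividing by $\val(u)$, we find that the slope in $\theta$ is $a$ over the annulus and $b$ over a disc.
\end{proof}

Each non-integral point defines a valuation on $\mathcal T$. Let $\mathcal B$ be the closure of the set of these valuations, for the topology of pointwise convergence. It is a compact metrizable quotient of each $\Sigma'_\pp$. For $f\in\mathcal T$, the function $v(f)\colon\mathcal B\to(-\infty,\infty]$ is continuous and bounded below. By density of non-integral points, every curve has a continuous map $\iota\colon\mathcal C\to\mathcal B$.

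\begin{lemma}\label{lem:osc}
Every $\xi\in\mathcal B$ of characteristic $p$ has an open neighborhood $\mathcal N$ such that, for every curve, each $v(\lambda_\pp)$ varies by at most $1$ on any connected subset of $\iota^{-1}(\mathcal N)$.
\end{lemma}
\begin{proof}
Two points of $\Sigma'_\pp$ above $\xi$ have the same traces over a common extension field, and hence the same semisimplification. By Proposition~\ref{prop:sl}, the image of this fiber in $\R/\Z$ is closed and countable. By compactness, there are a neighborhood $\mathcal N$ and an open interval in $\R/\Z$ which $\slp$ avoids above $\mathcal N$. By density, $v(\alpha_{1,\pp})$ avoids this interval modulo $\Z$ on $\iota^{-1}(\mathcal N)$.
\end{proof}

\begin{prop}\label{prop:constant}
There is some $n$ such that, on every curve, each $v(\lambda_\pp)$ is locally constant at all points of depth greater than $n$.
\end{prop}
\begin{proof}
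Say that $\xi\in\mathcal B$ is \emph{mobile} if there are $f\in\mathcal T$ with $v_\xi(f)<\infty$, an exponent $e$, and points $z_i$ on curves such that:
\begin{itemize}
\item the depth of $z_i$ tends to infinity, and $\iota(z_i)\to\xi$;
\item $v(\lambda^ef)$ is not locally constant at $z_i$.
\end{itemize}
If the proposition fails, compactness gives a mobile point with $f=1$. Let $\Sigma\neq\emptyset$ be the closure of the set of mobile points. Its points have characteristic $p$.

We first find a function which peaks in a small set. Choose $h_1,h_2,\ldots\in\mathcal T$ whose valuations separate the points of $\mathcal B$. Put $\Sigma_0=\Sigma$, and let $\Sigma_j\subset\Sigma_{j-1}$ be the set where $v(h_j)$ is minimal. The intersection of the $\Sigma_j$ is a single point. Let $\mathcal N$ be a neighborhood of this point as in Lemma~\ref{lem:osc}. We claim that there are $h\in\mathcal T$ and $c\in\R$ with
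\begin{equation}\label{eq:peak}
\min_\Sigma v(h)<c<\min_{\Sigma\smallsetminus\mathcal N}v(h).
\end{equation}
For large $j$ we have $\Sigma_j\subset\mathcal N$, so $h=1$ works with $\Sigma_j$ in place of $\Sigma$. If $h$ works for $\Sigma_j$ and $\Sigma_j\neq\Sigma_{j-1}$, then by compactness $hh_j^a$ works for $\Sigma_{j-1}$ when $a$ is large. This proves the claim.

Choose a mobile $\xi$ with $v_\xi(h)<c$, together with its data $f$, $e$, and $z_i$. Then $\iota(z_i)\in\mathcal N$ for large $i$. Fix a large integer $a$ and put $\Phi=v(\lambda^efh^a)$. This function cannot be locally constant at $z_i$ for two consecutive values of $a$. After adjusting $a$ and passing to a subsequence, we may assume that it is not locally constant at any $z_i$.

At a point $z$ where $\Phi$ is finite and not locally constant, there is a direction in which it strictly decreases. To see this, apply the slope formula to $\log|\lambda^efh^a|-\Phi(z)\log|u|$. We may therefore follow a path from $z_i$ along which $\Phi$ strictly decreases, and we continue it for as long as $\iota$ stays in $\mathcal N$. By Lemma~\ref{lem:osc}, along the path we have
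\begin{equation}\label{eq:path}
v(fh^a)\leq v_{z_i}(fh^a)+\textstyle\sum_\pp|e_\pp|.
\end{equation}
Since $v(f)$ is bounded below, this gives $v(h)<c$ along the path, provided that $a$ and then $i$ are large.

Since $v(fh^a)$ is bounded below, the total decrease of $\Phi$ along the path is bounded independently of $i$. By Lemma~\ref{lem:edge}, so is the total variation of $\theta$. Thus the depth tends to infinity with $i$, uniformly along the paths. Moreover, $\theta$ and the $v(\lambda_\pp)$ are bounded on each path, so the path stays in a compact subset of its curve. There $\Phi$ is locally constant off a finite graph, and the path cannot continue indefinitely. It must therefore reach a first point $z_i'$ with $\iota(z_i')\notin\mathcal N$.

The function $\Phi$ is not locally constant at $z_i'$. Let $\xi'$ be a limit point of the $\iota(z_i')$. By \eqref{eq:path}, $v_{\xi'}(fh^a)<\infty$, so $\xi'$ is mobile. But $\xi'\notin\mathcal N$ and $v_{\xi'}(h)\leq c$, which contradicts \eqref{eq:peak}.
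\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:halo}]
Locally on a base curve, the Fredholm series of $U_p$ factors at any given vertex of its Newton polygon, and the corresponding forms make up a vector bundle. Proposition~\ref{prop:constant} therefore shows that the multiplicity of each vector $(v(\lambda_\pp))_\pp$ is locally constant in depth greater than $n$. It follows that the multiset of these vectors is the same at all $\Qbar$-points of $U_{n+1}$. Apply Theorem~\ref{thm:degree} at the point $u=\varpi^{1/(n+1)}$, $y=0$, whose residue field has value group $\Z$. We see that all of the vectors lie in $(\frac1N\Z)^{S_p}$.

The $\Qbar$-points are dense in $\mathcal M(U_{n+1})$. So the Newton polygon of $U_p$, divided by $v(T_1)$, is the same at every rank-$1$ point of $U_{n+1}$, and hence of its image $\mathcal V$. The Fredholm series then factors over $\mathcal V$ at every vertex, and this decomposes $\EE|_{\mathcal V}$ into finite pieces. On each piece, the continuous function $(v(\lambda_\pp)/v(T_1))_\pp$ takes finitely many values on the dense set of $\Qbar$-points. Its level sets are therefore open and closed, and they are the $\EE_a$.
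\end{proof}

\subsection{Classical slopes}\label{sec:classical}
For an embedding $\tau\colon F\to E$, let $\omega_\tau$ be the character of $\OO_p^\times$ which equals $\tau$ on $\mu$ and is trivial on $P$. Put $\omega^n=\prod\omega_\tau^{n_\tau}$.

For $\chi$ of finite order and $k\in\Z^g$, let $\nu(k,\chi)$ be the weight which equals $\chi$ on $\mu$ and $\chi\prod\tau^{(k_\tau-2)/2}$ on $P$. Let $\mathcal S_k^\dagger(\chi)$ be the multiset of finite slopes of $U_p=\prod U_\pp^{e(\pp/p)}$ in this weight, with $\val(p)=1$. For $k\geq2$, let $\mathcal S_k(\chi)$ be the slopes on the forms which are locally polynomial of degree at most $k_\tau-2$ at each $\tau$. When the $k_\tau$ have the same parity, these forms are, up to twist, the classical quaternionic forms of weight $k$ with nebentypus determined by $\chi$ and $\vartheta$.

\begin{proof}[Proof of Theorem~\ref{thm:slopes}]
We claim that there are $m_0$ and $N$ such that, for $c$-balanced $\chi$ with $m(\chi)\geq m_0$, the multiset $\mathcal S_k^\dagger(\chi)$ is independent of $k\in\Z^g$ and lies in $(Np^{m(\chi)})^{-1}\Z$. It suffices to show that every sequence of $c$-balanced $\chi_i$ with $m(\chi_i)\to\infty$ has a subsequence for which this holds with a fixed $N$.

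Write $\chi_i|_P=\zeta_i^{\ell_i}$, where $\zeta_i$ has order $p^{m(\chi_i)}$ and $\ell_i\colon P\to\Z_p$ is surjective. After passing to a subsequence, $\chi_i|_\mu$ is constant and $\ell_i\to\ell$. Since the $\chi_i$ are $c$-balanced, $\ell$ is non-zero on each $P_\pp$. Hence $(1+u)^\ell$ defines an admissible weight $\nu_0$ in the corresponding component.

We have $\nu(k,\chi_i)\equiv\chi_i\pmod\varpi$ for every $k$. Taking $u=\zeta_i-1$, we see that $\nu(k,\chi_i)\to\nu_0$, uniformly in $k$. For large $i$, the valuation of $T_1$ at these weights is a fixed integer multiple of $\val(\zeta_i-1)$. The claim now follows from Theorem~\ref{thm:halo}.

Let $H^\dagger(\chi)$ and $H_k(\chi)$ be the generating series $\sum q^{\mathrm{slope}}$ of $\mathcal S_k^\dagger(\chi)$ and $\mathcal S_k(\chi)$. Let $\partial_\tau$ be the operator which replaces $\chi$ by $\chi\omega_\tau^{-1}$ and multiplies by $q$. The locally analytic BGG resolution \cite{Jones} resolves the classical forms of weight $\nu=\nu(k,\chi)$ by the overconvergent forms of weights $\nu\prod_{\tau\in J}\tau^{1-k_\tau}$. Here $J$ runs over sets of embeddings, and the term for $J$ sits in degree $|J|$, with slopes shifted by $\sum_{\tau\in J}(k_\tau-1)$. By the claim, this gives
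\[ H_k=\prod_\tau(1-\partial_\tau^{k_\tau-1})\,H^\dagger. \]
Taking $k=2$, we get $H^\dagger=\sum_{n\geq0}\partial^nH_2$. Substituting this back gives $H_k=\sum_{0\leq n\leq k-2}\partial^nH_2$.
\end{proof}

\appendix
\section{Complements on Galois representations}

We keep the notation of \S\ref{sec:setup}.

\subsection{Quasi-compactness}
\begin{lemma}\label{lem:compact}
After shrinking $U$, there is a pseudoaffinoid $\Omega$ over $U$, and a rank-$2$ representation $V$ of $\Gal_{F,S}$ over $\Omega$, with the following properties. The representation $V$ has a free lattice and topologically finitely generated image. For every $x\in\EE_U(\Qbar)$, we have $\rho_x\cong V_y$ for some $y\in\Omega(\Qbar)$ over the same point of $U$.
\end{lemma}
\begin{proof}
Put $\epsilon=|u|^3$, and assume $|\varpi|\leq\epsilon$. Let $I$ be the Iwahori subgroup at $p$. Choose a uniform principal congruence subgroup $I'\subset I$ on whose diagonal torus the weight is congruent to $1$ modulo $u^3$, over all of $U$. For a function $\phi$ on $I$, put
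\[ \|\phi\|=\sup_{m\geq0}\ \sup_{h_i\in I'}\ \epsilon^{-m}\,|(h_1-1)\cdots(h_m-1)\phi|_\infty. \]
This norm is $I$-invariant and submultiplicative, and $\|(h-1)\phi\|\leq\epsilon\|\phi\|$ for $h\in I'$.

Let $\phi_0$ be the function which applies the weight to the torus part of the Iwahori decomposition. It has finite norm. Indeed, by Lazard's description of $\Z_p[\![I']\!]$ in terms of ordered monomials, projection to the torus preserves powers of the maximal ideal. Rigid analytic functions of the unipotent coordinate also have finite norm. A finite slope eigenform lies in the image of a high power of $U_p$, so its values are finite sums of translates of $\phi_0$ times analytic functions. They therefore have finite norm.

Scale the eigenform to have norm $1$. Modulo $u^3$ it is then $I'$-invariant. Consequently, modulo $u^3$, all of our systems of eigenvalues outside $S$ factor through one finite ring, namely the image of the Hecke algebra acting on $\F$-valued forms of level $I'$. By the Chebotarev density theorem, there is an open normal subgroup $H\subset\Gal_{F,S}$, independent of $x$, such that
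\[ \tr\rho_x(\sigma h)\equiv\tr\rho_x(\sigma)\pmod{u^3}\qquad(\sigma\in\Gal_{F,S},\ h\in H). \]

Let $\mathcal A$ be the ring generated by the image of $\rho_x$ over the integers of its coefficient field. Let $J\subset\mathcal A$ be the ideal generated by the $\rho_x(h)-1$. Since $p$ is odd, the Cayley--Hamilton theorem gives $a^2\in u^3\mathcal A$ for $a\in J$. Elements of $J$ therefore anticommute modulo $u^3$. Thus $abc\equiv-bca\equiv-abc$ for $a,b,c\in J$, and so $J^3\subset u^3\mathcal A$. If $\Lambda$ is a stable lattice, then $\Lambda+u^{-1}J\Lambda+u^{-2}J^2\Lambda$ is a stable lattice on which $H$ acts trivially modulo $u$.

The maximal pro-$p$ quotient of $H$ is topologically finitely generated. Integral representations with $\rho(H)\subset1+uM_2$ are therefore parametrized by a Zariski-closed subspace $\Omega$ of a polydisc over $U$. The coordinates are the entries of $(\rho(h)-1)/u$ for generators $h$, and the entries of $\rho(\sigma)^{\pm1}$ for coset representatives $\sigma$.
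\end{proof}

\subsection{Rigidity in fixed weight}
\begin{lemma}\label{lem:isolated}
There is a dense Zariski-open subset of the non-ordinary part of $\EE^{\mathrm{rig}}$ whose points $x$ have the following property. The pair $(\tr\rho_x,(\alpha_{1,\pp}(x))_\pp)$ is isolated, for uniform convergence, among the pairs $(\tr\rho,(\alpha_\pp)_\pp)$ over $\Qbar$ such that $\det\rho=\det\rho_x$ and, for all $\pp$, there is a non-zero map
\[ D(\kappa_{1,\pp,x})\otimes D_{\alpha_\pp}\to D(\rho|_{\Gal_{K_\pp}}). \]
\end{lemma}
\begin{proof}
Let $\mathfrak X$ be the absolutely irreducible locus in the rigid space of pseudocharacters of $\Gal_{F,S}$ with the given determinant \cite{Che2}. By perfectness of cohomology in families \cite[Theorem 4.4.5]{KPX}, the existence of such maps defines a Zariski-closed subspace
\[ \mathfrak X_{\mathrm{fs}}\subset\mathfrak X\times\WW^{\mathrm{rig}}\times\Gm^{S_p}. \]
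The locus where $\mathfrak X_{\mathrm{fs}}\to\WW^{\mathrm{rig}}$ is quasi-finite is Zariski-open. It suffices to find, on each non-ordinary irreducible component of $\EE^{\mathrm{rig}}$, one point which maps to this locus.

Choose a classical point $x$ whose weights $k_\tau$ are large compared with its slopes and with the $[K_\pp:\Q_p]$. It is cuspidal, so $\rho_x$ is absolutely irreducible. We use repeatedly that a non-zero map of rank-$1$ modules has image generated by a product $\prod t_\tau^{n_\tau}$ of the factors of $t$, with $n_\tau\geq0$ \cite[Corollary 6.2.9]{KPX}.

The point $x$ is not CM. Otherwise, over a finite extension of $F_\pp$, the module attached to $\delta_{1,\pp}$ would map non-trivially to the module of one of two Galois characters. Comparing Sen weights gives $n_\tau\in\{0,k_\tau-1\}$. Each slope would then be either zero or large, contrary to our choice.

By \cite[Theorem B]{NT}, $H^1_f(F,\ad^0\rho)=0$ for the representation $\rho$ attached to any non-CM Hilbert cusp form of regular weight. The local components of $x$ are generic, so local-global compatibility gives $H^1_g(F,\ad^0\rho_x)=H^1_f(F,\ad^0\rho_x)=0$.

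Suppose that the fiber of $\mathfrak X_{\mathrm{fs}}$ has positive dimension at $x$. Choose a small disc mapping non-constantly to it, with center mapping to $x$, and carrying a family $\rho$ of representations. At each point of the disc, consider the saturation of the image of the given map. Its exponents $n_\tau$ are bounded in terms of the slope, because $D(\rho)$ is \'etale. On a small enough disc, continuity of Sen weights then forces $n_\tau=0$.

So at each point of the disc, $D(\rho|_{\Gal_{K_\pp}})$ is an extension of de Rham modules of rank $1$, with the weights of $\rho_x$ in the non-critical order. Such an extension is de Rham. By \cite[Th\'eor\`eme B]{BC}, the family is de Rham, and so are its Artinian quotients. If $\rho$ were non-constant, its first non-trivial order of variation would give a non-zero class in $H^1_g(F,\ad^0\rho_x)$. Hence $\rho$ is constant. The $\alpha_\pp$ are then determined, up to finitely many choices, by the Frobenius eigenvalues on $D_{\mathrm{pst}}(\rho_x|_{\Gal_{K_\pp}})$. They are therefore constant as well, which is a contradiction.
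\end{proof}

\end{document}
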